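# Graphs of bounded merge-width are polynomially χ-bounded

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the edges of a graph of radius-2 merge-width at most $k$ can be partitioned into $2k$ comparability graphs. Hence $\chi\le\omega^{2k}$, which proves a conjecture of Dreier and Toruńczyk. The exponent is optimal up to a constant factor. The radius is also optimal: bounded radius-1 merge-width does not imply $\chi$-boundedness. The same method determines the optimal exponent for twin-width up to an additive $1$, and for clique-width and rank-width up to a constant factor. It also gives polynomial bounds for digraphs.

## 1. Introduction

A graph class is *polynomially $\chi$-bounded* if the chromatic number $\chi$ of its graphs and their induced subgraphs is bounded by a polynomial in the clique number $\omega$.

Dreier and Toruńczyk [10] introduced the radius-$r$ merge-width $\mathrm{mw}_r$, defined in Section 3. A class has *bounded merge-width* if $\mathrm{mw}_r$ is bounded on it for each $r$. This includes all classes of bounded expansion, bounded clique-width or bounded twin-width. They posed the following problem, recorded as Conjecture 1.3 in [5].

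**Conjecture (Dreier–Toruńczyk).** Classes of bounded merge-width are polynomially $\chi$-bounded.

### Previous results

To our knowledge, the best previous results are as follows.

- **Merge-width.** Bonamy and Geniet [5] proved $\chi\le(\omega+1)!\,k^{2\omega-2}$ when $\mathrm{mw}_2\le k$. They asked whether bounded $\mathrm{mw}_1$ suffices for $\chi$-boundedness [5, Question 1.4].
- **Twin-width.** Bonnet et al. [8] proved an exponential bound, and Pilipczuk and Sokołowski [15] a quasi-polynomial one. Bourneuf and Thomassé [9] proved that twin-width $d$ implies $\chi=O(\omega^{k_d})$ for some $k_d$.
- **Clique-width and rank-width.** Bonamy and Pilipczuk [6] showed that the optimal exponent for clique-width $k$ lies between $\Omega(\log k)$ and $2^{2^{O(k\log k)}}$, and pointed out this gap. See [13] for a similar lower bound for rank-width.
- **Digraphs.** Tang and Zhang [16] and Aubian and Coulomb [3] proved that tournaments of bounded twin-width are $\vec\chi$-bounded, as conjectured in [1]. Aubian and Coulomb asked whether this holds for all digraphs, and whether the bound for tournaments can be polynomial.

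### New results

A *comparability graph* is the graph of comparable pairs of a strict partial order.

**Theorem 1.** If $\mathrm{mw}_2(G)\le k$, then $E(G)$ can be partitioned into $2k$ comparability graphs, and
$$\chi(G)\le\omega(G)^{2k}.$$
In particular, the conjecture holds.

**Theorem 2.** If $G$ has twin-width at most $d$, then $E(G)$ can be partitioned into $d+1$ comparability graphs, and $\chi(G)\le\omega(G)^{d+1}$. If $G$ has rank-width or clique-width at most $k$, the same holds with $2k+2$ in place of $d+1$.

**Theorem 3.** For all $d,w\ge1$ there is a graph with $\omega\le w$ and $\chi\ge\binom{w+d-1}{d}$ that has twin-width at most $d$, clique-width and rank-width at most $2d$, and $\mathrm{mw}_r\le4d$ for every $r$.

Call the infimum of all $\alpha\ge 0$ such that $\chi=O(\omega^\alpha)$ on a class its *optimal exponent*. Theorems 1–3 bound it as follows.

| Class | Lower bound | Upper bound |
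|---|---|---|
| radius-2 merge-width $\le k$ | $\lfloor k/4\rfloor$ | $2k$ |
| twin-width $\le d$ | $d$ | $d+1$ |
| clique-width $\le k$, or rank-width $\le k$ | $\lfloor k/2\rfloor$ | $2k+2$ |

The next theorem answers the question of Bonamy and Geniet negatively.

**Theorem 4.** There are triangle-free graphs with $\mathrm{mw}_1\le4$ and arbitrarily large chromatic number.

For a digraph $D$, let $\vec\chi(D)$ be the least number of acyclic induced subdigraphs covering its vertices. The *backedge graph* of a linear order $<$ on $V(D)$ has an edge $uv$ for each arc $(u,v)$ with $v<u$. Let $\vec\omega(D)$ be the least clique number of a backedge graph [1]. We answer both questions of Aubian and Coulomb positively.

**Theorem 5.** A digraph $D$ of twin-width at most $d$ satisfies $\vec\chi(D)\le\vec\omega(D)^{2d+2}$. If $\mathrm{mw}_2(D)\le k$, then $\vec\chi(D)\le\vec\omega(D)^{4k}$.

### The method

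The starting point is Wang's proof that capped graphs are polynomially $\chi$-bounded [17]. There, a colouring by clique-size ranks is obstructed only by certain induced monotone paths on three vertices, which are failures of transitivity. Wang controls these paths with an auxiliary conflict graph whose chromatic number is bounded independently of $\omega$.

We carry this idea over to decomposition trees. Our conflict graph has as its vertices local partial orders placed at the nodes of a tree. A proper colouring of it leaves no monochromatic failure of transitivity, and ranks then colour the original graph.

Splitting edges according to the lowest common ancestor of their ends also underlies the delayed decompositions of [9]. Other borrowed ideas are credited where they occur. The only external result we use is that rank-width is at most clique-width [14].

## 2. The conflict lemma

A digraph is an irreflexive relation $D$ on a finite nonempty set $V$. We regard a graph as a symmetric digraph.

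For $u\ne v$, the *type* $\tau(u,v)$ records whether $(u,v)\in D$ and whether $(v,u)\in D$. Disjoint sets $X,Y$ are *homogeneous* if $\tau$ is constant on $X\times Y$. A vertex $w\notin A$ *splits* $A$ if $A$ and $\{w\}$ are not homogeneous.

A *hierarchy* is a family of nonempty subsets of $V$, called *nodes*, that contains $V$ and all singletons, and in which any two nodes are nested or disjoint. A node is *inner* if it is not a singleton. The *children* of an inner node $A$ are the maximal nodes properly contained in $A$. They partition $A$, and $A_v$ denotes the child containing $v$. The hierarchy is *binary* if every inner node has two children. We write $u\vee v$ for the least node containing $u$ and $v$.

A *local order at $A$* is a strict partial order $\prec$ on the children of $A$. Local orders at different nodes are regarded as distinct. We use three further terms.

- The order $\prec$ is *safe* if $X\prec Y\prec Z$ implies $X\times Z\subseteq D$.
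- It *captures* a pair $(u,v)$ if $u\vee v=A$ and $A_u\prec A_v$.
- It *threatens* a node $C$ if it captures $(c,w)$ or $(w,c)$ for some $c\in C$ and some vertex $w$ that splits $C$.

An order with no three-element chain is safe. An order that threatens $C$ is located at a node properly containing $C$.

**Lemma 6 (conflict lemma).** Suppose that each inner node of a hierarchy carries at most $q$ safe local orders, that no pair is captured twice, and that each node is threatened by at most $p$ of these orders. Then the captured arcs of $D$ can be partitioned into $p+q$ strict partial orders on $V$.

*Proof.* Say that two local orders *conflict* if they are at the same node, or if one threatens the node of the other. Colour the local orders greedily, from the root downwards. Each order conflicts with at most $p+q-1$ previously coloured orders. So $p+q$ colours suffice to give conflicting orders different colours.

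Let $D_i$ consist of the arcs captured by orders of colour $i$. This relation is irreflexive, and we show that it is transitive. Let $(u,v),(v,w)\in D_i$ be captured by $\prec$ at $A$ and by $\prec'$ at $B$, respectively. Both nodes contain $v$, so they are nested.

*Case $A=B$.* The two orders have the same colour, so they coincide. Thus $A_u\prec A_v\prec A_w$. Hence $\prec$ captures $(u,w)$, and $(u,w)\in D$ by safety.

*Case $A\subsetneq B$.* Here $A\subseteq B_v$. Therefore $w\notin A$ and $B_u=B_v$, so $\prec'$ captures $(u,w)$. The two orders have the same colour, so $\prec'$ does not threaten $A$. Hence $w$ does not split $A$, and $(v,w)\in D$ gives $(u,w)\in D$.

*Case $B\subsetneq A$.* Symmetrically, $\prec$ captures $(u,w)$ and $u$ does not split $B$. So $(u,v)\in D$ gives $(u,w)\in D$.

In every case $(u,w)\in D_i$. ∎

The second ingredient is the classical rank colouring behind Mirsky's theorem.

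**Lemma 7.** If $G$ is the union of $s$ comparability graphs on $V(G)$, then $\chi(G)\le\omega(G)^s$.

*Proof.* Let $r_i(v)$ be the largest size of a chain ending at $v$ in the $i$th partial order. Chains are cliques of $G$, so $1\le r_i(v)\le\omega(G)$. The ends of an edge of the $i$th graph have different values of $r_i$. Thus $v\mapsto(r_1(v),\dots,r_s(v))$ is a proper colouring. ∎

## 3. Merge-width

A *merge sequence* [5, 10] is a sequence $(\mathcal P_1,R_1),\dots,(\mathcal P_m,R_m)$ with the following properties.

- **(M1)** Each $\mathcal P_t$ is a partition of $V$. The partition $\mathcal P_1$ consists of singletons, $\mathcal P_m=\{V\}$, and $\mathcal P_{t+1}$ is coarser than or equal to $\mathcal P_t$.
- **(M2)** $R_1\subseteq\dots\subseteq R_m\subseteq\binom V2$.
- **(M3)** For all $P,Q\in\mathcal P_t$, possibly equal, $\tau$ is constant on the pairs $(u,v)\in P\times Q$ with $u\ne v$ and $uv\notin R_t$.

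For a graph, (M3) says that these pairs are all edges or all non-edges.

The *radius-$r$ width* of the sequence is the least $k\ge1$ such that, for every $t<m$, every ball of radius $r$ in the graph $(V,R_{t+1})$ meets at most $k$ parts of $\mathcal P_t$. The parameter $\mathrm{mw}_r$ is the minimum radius-$r$ width of a merge sequence.

Throughout this section, fix a digraph $D$ and a merge sequence of radius-2 width at most $k$. Appending the term $(\{V\},\binom V2)$ does not increase the width. We may therefore assume that $\mathcal P_{m-1}=\{V\}$ and $R_m=\binom V2$.

### 3.1 The hierarchy of centred parts

For $t<m$, call a set $X$ *centred at time $t$* if $X\in\mathcal P_t$ and there is a vertex $z\in V$ such that $xz\in R_{t+1}$ for all $x\in X\setminus\{z\}$. Bonamy and Geniet [5] use such centres in a degeneracy argument, which we adapt in the first paragraph of the proof of Lemma 8.

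Singletons are centred at time $1$, and $V$ is centred at time $m-1$. By (M1), the sets that are centred at some time form a hierarchy $\mathcal F$.

For $X\in\mathcal F$, let $t(X)$ be the **last** time at which $X$ is centred. Let $\mathcal Q(X)$ be the set of parts of $\mathcal P_{t(X)}$, other than $X$, that are joined to $X$ by a pair in $R_{t(X)+1}$. We record three facts.

- **(F1)** $|\mathcal Q(X)|\le k-1$. Indeed, $X$ and all members of $\mathcal Q(X)$ meet the radius-2 ball in $(V,R_{t(X)+1})$ around a centre of $X$.
- **(F2)** Every vertex that splits $X$ lies in a member of $\mathcal Q(X)$. Indeed, by (M3) it is joined to $X$ by a pair in $R_{t(X)}\subseteq R_{t(X)+1}$.
- **(F3)** Every node $Y$ with $t(Y)\ge t(X)$ is a union of parts of $\mathcal P_{t(X)}$. Moreover, $Y\supsetneq X$ implies $t(Y)>t(X)$. Both statements follow from (M1).

List the children of each inner node in nondecreasing order of $t(\cdot)$, breaking ties arbitrarily. The words *earlier* and *later* refer to this list.

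**Lemma 8.** The children of an inner node $A$ can be coloured with $1,\dots,k$ so that one of the following holds.

1. Between any two distinct children of the same colour, all arcs are present in both directions.
2. Between any two distinct children of the same colour, there are no arcs.

*Proof.* Link a child $X$ to a later child $Y$ if $Y$ contains a member of $\mathcal Q(X)$. By (F1), each child is linked to at most $k-1$ later children. Colour the children greedily from last to first, using $k$ colours, so that linked children get different colours.

Let $s$ be the **first** time at which $A$ is centred. By (M3), all pairs $(u,v)$ of distinct vertices of $A$ with $uv\notin R_s$ have the same type. This set of pairs is closed under reversal. So, if it is nonempty, the common type is either "both arcs" or "no arc".

Let $X$ be earlier than $Y$ and of the same colour, and take $x\in X$ and $y\in Y$. It suffices to show that $\tau(x,y)$ is this common type.

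Put $t=t(X)$. Since $X\subsetneq A\in\mathcal P_s$, we have $t<s$. By (F3), the part of $\mathcal P_t$ containing $y$ lies in $Y$. As $X$ and $Y$ are not linked, $xy\notin R_{t+1}$.

For $t<j\le s$, let $X^j$ be the part of $\mathcal P_j$ containing $X$. Then $X\subseteq X^j\subseteq A$. We find vertices $x_{t+1},\dots,x_s$ satisfying
$$x_j\in X^j\setminus\{y\},\qquad x_jy\notin R_j,\qquad \tau(x_j,y)=\tau(x,y).$$

Start with $x_{t+1}=x$. Suppose that $x_j$ has been found, where $t<j<s$.

The part $X^j$ is not centred at time $j$. Otherwise it would be a node between $A$ and its child $X$, and so would equal one of them. But $X$ is not centred after time $t$, and $A$ is not centred before time $s$.

In particular, $y$ is not a centre of $X^j$ at time $j$. So there is $x_{j+1}\in X^j\setminus\{y\}$ with $x_{j+1}y\notin R_{j+1}$. Both $x_j$ and $x_{j+1}$ lie in $X^j$, and neither $x_jy$ nor $x_{j+1}y$ lies in $R_j$. By (M3), $\tau(x_{j+1},y)=\tau(x_j,y)$. Since $X^j\subseteq X^{j+1}$, the induction continues.

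Finally, $x_s$ and $y$ are distinct vertices of $A$ with $x_sy\notin R_s$. Hence $\tau(x,y)=\tau(x_s,y)$ is the common type. ∎

### 3.2 The local orders

Fix a colouring from Lemma 8 at each inner node $A$. Define $k+1$ local orders at $A$.

- For $1\le c\le k$, put $X\prec_A^cY$ if $X$ is earlier than $Y$, the child $Y$ has colour $c$, and $X$ does not have colour $c$.
- If alternative 1 of Lemma 8 holds, put $X\prec_A^0Y$ whenever $X$ is earlier than $Y$ and they have the same colour. Otherwise let $\prec_A^0$ be empty.

For $c\ge1$ there are no children with $X\prec_A^cY\prec_A^cZ$, so $\prec_A^c$ is a safe strict partial order. The order $\prec_A^0$ is a disjoint union of chains, and it is safe by Lemma 8. The reverses of all these orders are safe for the same reasons.

Any two children are comparable in at most one of these orders. If there is an arc between them, they are comparable in exactly one.

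**Lemma 9.** Each node is threatened by at most $k-1$ of the local orders.

*Proof.* Fix a node $A$ and a part $Q\in\mathcal Q(A)$. By (F1) and (F2), it suffices to show that the vertices of $Q$ that split $A$ account for at most one threatening order.

By (F3), every node properly containing $A$ either contains $Q$ or is disjoint from it. Hence $B=a\vee w$ is the same node for all $a\in A$ and $w\in Q$. Let $X$ be the child of $B$ containing $A$. Then $t(X)\ge t(A)$.

Suppose that $w\in Q$ splits $A$. Then $X$ and $B_w$ are distinct and not homogeneous, so by Lemma 8 they have different colours. The unique order comparing them is $\prec_B^c$, where $c$ is the colour of the later of the two.

If $B_w$ is earlier than $X$ for every such $w$, then $c$ is always the colour of $X$. Otherwise some such $B_w$ is later than $X$. Then $t(B_w)\ge t(X)\ge t(A)$, and (F3) gives $Q\subseteq B_w$. So all vertices of $Q$ give the same pair of children. In both cases only one order occurs. ∎

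**Proof of Theorem 1.** Apply Lemma 6 with $p=k-1$ and $q=k+1$. The captured arcs are partitioned into $2k$ strict partial orders. Each edge of $G$ is captured in exactly one direction, so this partitions $E(G)$ into $2k$ comparability graphs. Lemma 7 gives $\chi(G)\le\omega(G)^{2k}$. ∎

## 4. Twin-width, rank-width and digraphs

In a binary hierarchy, give each inner node one local order by ordering its two children arbitrarily. This order and its reverse are safe. Every pair of distinct vertices is captured in exactly one direction. A node $A$ is threatened precisely by the orders at the nodes of
$$\Sigma(A)=\{a\vee w:\ a\in A,\ w\text{ splits }A\}.$$
By Lemmas 6 and 7, Theorem 2 follows once we find binary hierarchies in which $|\Sigma(A)|\le d$, respectively $|\Sigma(A)|\le2k+1$, for every node $A$.

**Proof of Theorem 2 for twin-width.** A *contraction sequence* is a sequence of partitions leading from the singletons to $\{V\}$, merging two parts at each step. The *red degree* of a part is the number of other current parts with which it is not homogeneous. A graph or digraph has twin-width at most $d$ if it has a contraction sequence in which all red degrees are at most $d$.

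The parts occurring in such a sequence form a binary hierarchy. Take a node $A$ and a partition $\mathcal P$ of the sequence that contains it. The vertices splitting $A$ lie in at most $d$ parts of $\mathcal P$. Every node properly containing $A$ is a union of parts of $\mathcal P$. So, for $a\in A$ and $w\notin A$, the node $a\vee w$ depends only on the part containing $w$. Hence $|\Sigma(A)|\le d$. ∎

**Proof of Theorem 2 for rank-width and clique-width.** By [14], it suffices to treat rank-width. A graph has rank-width at most $k$ if it has a binary hierarchy $\mathcal B$ such that, for each $S\in\mathcal B$, the $S\times(V\setminus S)$ adjacency matrix $M_S$ has rank at most $k$ over $\mathbb F_2$.

Call a nonempty subset of $S$ an *$S$-flat* if it consists of all vertices whose rows in $M_S$ have prescribed entries in some set of columns. If $X\subsetneq X'$ are $S$-flats, the row of any vertex of $X'\setminus X$ lies outside the affine hull of the rows of $X$. These hulls have dimension between $0$ and $k$. Thus an increasing sequence of $S$-flats grows strictly at most $k$ times.

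For $S\in\mathcal B\setminus\{V\}$, enumerate its sibling as $w_1,\dots,w_\ell$. For $0\le j\le\ell$, let $\Pi(S,j)$ be the partition of $S$ according to neighbourhoods in $V\setminus(S\cup\{w_1,\dots,w_j\})$. Put $\Pi(V,0)=\{V\}$.

For $j\ge1$, each class of $\Pi(S,j)$ is a union of at most two classes of $\Pi(S,j-1)$. For inner $S$, each class of $\Pi(S,0)$ is a union of at most one class from the last partition of each child of $S$. So the classes of all these partitions form a binary hierarchy.

Let $A\ne V$ be a node of this hierarchy, say $A\in\Pi(S,j)$, and let $T$ be the parent of $S$ in $\mathcal B$. Every vertex splitting $A$ lies in $T$. Follow the class containing $A$ through
$$\Pi(S,j),\dots,\Pi(S,\ell),\ \Pi(T,0),\dots,\Pi(V,0).$$
This visits every node containing $A$. So $|\Sigma(A)|$ is at most the number of steps at which the intersection of the class with $T$ grows.

Up to $\Pi(S,\ell)$, these intersections are $S$-flats. From $\Pi(T,0)$ onwards, they are $T$-flats. There is one step in between. Hence $|\Sigma(A)|\le k+1+k$. ∎

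**Proof of Theorem 5.** Section 3 and the twin-width argument above apply to digraphs. Apply Lemma 6 once to the local orders constructed there and once to their reverses. Reversal preserves threats, and the reverses are safe. Every arc is captured in one of the two applications. Thus $D$ is a union of $s$ strict partial orders, where $s=2d+2$ for twin-width and $s=4k$ for merge-width.

Choose a linear order $<$ whose backedge graph $B$ has clique number $\vec\omega(D)$. Intersecting each of the $s$ partial orders with $>$ expresses $B$ as a union of $s$ comparability graphs, as observed in [2]. Stable sets of $B$ induce acyclic subdigraphs of $D$. By Lemma 7, $\vec\chi(D)\le\chi(B)\le\vec\omega(D)^s$. ∎

## 5. The exponent must be linear in the width

We prove Theorem 3 with a variant of the twincut construction of Bonnet, Bourneuf, Duron, Geniet, Thomassé and Trotignon [7]. We attach a whole graph to each branch, instead of a single vertex.

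### The construction

Given graphs $F$ and $H$, put $N=\chi(F)$ and define $F*H$ as follows.

Start with one copy of $F$, at level $1$. For each vertex $x$ in a copy at level $i<N$, create a new copy of $F$ at level $i+1$, called the *child copy* of $x$. There are no edges between different copies of $F$.

A *branch* is a sequence $x_1,\dots,x_N$ in which $x_1$ lies at level $1$ and each $x_{i+1}$ lies in the child copy of $x_i$. For each branch, add a new copy of $H$ and join all its vertices to all vertices of the branch.

Branches are stable sets, so
$$\omega(F*H)\le\max\{\omega(F),\omega(H)+1\}.$$

In a proper colouring, every copy of $F$ uses at least $N$ colours. We can therefore choose, level by level, a branch with $N$ distinct colours. Its copy of $H$ avoids these colours, so
$$\chi(F*H)\ge\chi(F)+\chi(H).$$

Put $G_{1,w}=K_w$ and $G_{d,1}=K_1$. For $d,w\ge2$, put $G_{d,w}=G_{d-1,w}*G_{d,w-1}$. Induction and Pascal's identity give
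$$\omega(G_{d,w})\le w,\qquad \chi(G_{d,w})\ge\binom{w+d-1}{d}.$$

It remains to bound the widths. For a vertex $x$ in a copy of $F$, let $L_x$ be the union of the copies of $H$ whose branches contain $x$. Let $M_x$ be the union of all copies of $F$ descending from $x$, which is empty at level $N$. For a subset $X$ of a copy of $F$, put $L_X=\bigcup_{x\in X}L_x$ and $M_X=\bigcup_{x\in X}M_x$.

For a copy $C$ of $F$, put $U_C=C\cup L_C\cup M_C$. The construction has the following two properties.

- **(a)** Each edge within $U_C$ lies within $C$, lies within some $L_x\cup M_x$ with $x\in C$, or joins some $x\in C$ to $L_x$. Each $x$ is adjacent to all of $L_x$.
- **(b)** The only vertices outside $U_C$ with neighbours in $U_C$ are those from which $C$ descends. Each has neighbourhood exactly $L_C$ in $U_C$.

### Twin-width

Let $F$ have twin-width at most $e$. We show that
$$\operatorname{tww}(F*H)\le\max\{\operatorname{tww}(H),\,e+1,\,3\},\tag{1}$$
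$$\operatorname{tww}(F*H)\le\max\{\operatorname{tww}(H),\,e+2\}.\tag{2}$$

First contract each copy of $H$ to one part, using an optimal sequence. At this stage non-homogeneous pairs occur only within a copy of $H$.

Next process the copies $C$ of $F$ from the deepest level upwards. Processing $C$ will reduce $U_C$ to the two parts $L_C$ and $C\cup M_C$. Meanwhile, the vertices from which $C$ descends are still singletons, and no part mixes vertices from copies of $F$ with vertices from copies of $H$. By (b), every part inside $U_C$ is homogeneous with every part outside it.

When we start processing $C$, the parts in $U_C$ are $\{x\}$, $L_x$ and $M_x$ for $x\in C$. Empty sets are ignored throughout. Follow an optimal contraction sequence of $C$, maintaining parts $X,L_X,M_X$ for each current part $X$ of $C$. By (a), the only possible non-homogeneous pairs, besides those within $C$, are $(X,L_X)$ and $(L_X,M_X)$.

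To simulate the merge of $X$ and $Y$, first merge $M_X$ with $M_Y$. The new part has red degree at most $2$. Then proceed in one of two ways.

- For (1), merge $L_X$ with $L_Y$, and then $X$ with $Y$. Parts within $C$ have red degree at most $e+1$, and all others at most $3$.
- For (2), merge $X$ with $Y$, and then $L_X$ with $L_Y$. Parts within $C$ have red degree at most $e+2$, and all others at most $2$.

When $C$ has become one part, merge it with $M_C$. After processing level $1$, merge the last two parts. This proves (1) and (2).

Complete graphs have twin-width $0$. By induction, (2) gives $\operatorname{tww}(G_{2,w})\le2$, and then (1) gives $\operatorname{tww}(G_{d,w})\le d$ for all $d\ge3$.

### Clique-width and rank-width

The clique-width $\operatorname{cw}$ is the least number of labels needed to build a graph using four operations: creating a labelled vertex, taking a disjoint union, adding all edges between two different labels, and renaming a label. We claim that
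$$\operatorname{cw}(F*H)\le\max\{\operatorname{cw}(H),\operatorname{cw}(F)+2\}.$$

Fix an optimal expression for $F$ and two labels $\lambda,\mu$ that it does not use. From the deepest level upwards, we build $U_C$ with label $\lambda$ on $L_C$ and label $\mu$ elsewhere.

For $x\in C$, we can build $L_x\cup M_x$ with $\lambda$ on $L_x$ and $\mu$ on $M_x$. At level $N$, we do this by building $H$ and renaming all its labels to $\lambda$. At other levels it is the induction hypothesis.

In the expression for $F$, replace the creation of $x$ with label $i$ by the following: build $L_x\cup M_x$, add $x$ with label $i$, and join $i$ to $\lambda$. The remaining operations of the expression do not involve $\lambda$ or $\mu$. At the end, rename all labels of $C$ to $\mu$. By (a), this builds $U_C$ as required, and the claim follows.

Since $\operatorname{cw}(K_w)\le2$, we obtain $\operatorname{cw}(G_{d,w})\le2d$. By [14], the rank-width is also at most $2d$.

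### Merge-width

We check that $\mathrm{mw}_r(G)\le2c$ whenever $\operatorname{cw}(G)\le c$.

The vertex sets of the subexpressions of an expression with $c$ labels form a binary hierarchy. Each node $S$ has at most $c$ classes under the relation "same neighbourhood outside $S$", because vertices with the same label are equivalent.

Starting from the singletons, replace two siblings by their parent, one pair at a time. At each stage let $\mathcal P_t$ consist of the classes of the current nodes. Let $R_t$ consist of all pairs lying within a current node.

Classes of different current nodes are homogeneous, so this is a merge sequence. Every component of $(V,R_{t+1})$ is a union of at most two nodes of stage $t$, so it meets at most $2c$ parts of $\mathcal P_t$.

Hence $\mathrm{mw}_r(G_{d,w})\le4d$ for every $r$. This completes the proof of Theorem 3. ∎

## 6. Radius one does not suffice

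We first encode a strategy that forces many colours in the online colouring of forests, in the spirit of Bean [4] and of the game graphs of [12]. We then pass to an arc graph, as in [11].

**Lemma 10.** For every $j\ge1$ there are a rooted tree $T$ and a graph $J$ on its nodes such that:

1. every edge of $J$ joins a node to one of its ancestors;
2. on each root-to-leaf path, each node has at most one $J$-neighbour below it on that path;
3. $\chi(J)\ge j$.

*Proof.* We also construct, for each leaf $\ell$, a set $S(\ell)$ of nodes on the path from the root to $\ell$. No member of $S(\ell)$ will have a $J$-neighbour below it on that path. Every proper colouring of $J$ will use at least $j$ colours on some $S(\ell)$, which implies condition 3.

For $j=1$, take a single node $\ell$ and $S(\ell)=\{\ell\}$.

Given the construction for $j$, hang a new copy of it below each leaf $\ell$. Give each leaf $\ell'$ of that copy two children $a$ and $b$. Leave $a$ isolated in $J$, and join $b$ to all of $S(\ell')$. Put
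$$S(a)=S(\ell)\cup S(\ell'),\qquad S(b)=S(\ell)\cup\{b\}.$$

There are no edges between different copies. On the path to $b$, only the nodes of $S(\ell')$ gain a lower neighbour, and they had none before. So conditions 1 and 2 hold, and the members of $S(a)$ and $S(b)$ have no lower neighbours on their respective paths.

Given a proper colouring, choose $\ell$, and then $\ell'$ in the copy below it, so that $S(\ell)$ and $S(\ell')$ each receive at least $j$ colours. If $S(a)$ receives at least $j+1$ colours, we are done. Otherwise $S(\ell)$ and $S(\ell')$ receive the same $j$ colours. The node $b$ avoids these colours, so $S(b)$ receives $j+1$. ∎

**Proof of Theorem 4.** Take $T$ and $J$ from Lemma 10, with $j\ge2$. The vertices of $G$ are the pairs $(x,y)$ such that $xy\in E(J)$ and $y$ is an ancestor of $x$. Its edges are all pairs of the form $\{(x,y),(y,z)\}$. Let $O_x$ be the set of vertices with first coordinate $x$. Each $O_x$ is stable.

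*The graph $G$ is triangle-free.* In a triangle, take a vertex $(x,y)$ whose first coordinate is deepest in $T$. The other two vertices must both lie in the stable set $O_y$, a contradiction.

*The chromatic number is large.* Given a proper colouring of $G$, assign to each node $x$ the set of colours used on $O_x$. For a vertex $(x,y)$, its colour belongs to the set of $x$ but not to the set of $y$. This properly colours $J$, so $\chi(G)\ge\log_2j$.

*The radius-1 merge-width is at most four.* Run a depth-first search of $T$, in which each step enters or finishes one node. Call a node *active* if it has been entered but not finished. At each moment, let $\mathcal P_t$ consist of the nonempty sets among the following:

- the set $O_x$, for each active node $x$;
- the union $Z$ of the sets $O_x$ over all finished nodes $x$;
- the singletons of all remaining vertices.

Let $R_t$ consist of the edges of $G$ both of whose ends have an already entered first coordinate. Conditions (M1) and (M2) are immediate.

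We check (M3). All edges within or between parts of the first two kinds lie in $R_t$. Pairs of singleton parts satisfy (M3) trivially.

It remains to compare a vertex $(h,y)$, where $h$ has not been entered, with a part of the first two kinds. The neighbours of $(h,y)$ are the vertices of $O_y$ and the vertices $(g,h)$. In the latter case $g$ descends from $h$, so it has not been entered. Moreover, $y$ is not finished, because its descendant $h$ has not been entered. Thus $(h,y)$ has no neighbour in $Z$. For active $x$, it is adjacent to all of $O_x$ if $x=y$, and to none of $O_x$ otherwise. This proves (M3).

Finally, we count the parts of $\mathcal P_t$ met by the radius-1 ball around $(x,y)$ in $(V(G),R_{t+1})$. If $x$ has not been entered by time $t+1$, the ball is a single vertex. Otherwise the ball is covered by the following four sets.

1. The vertex $(x,y)$ itself.
2. The set $O_y$. It lies in one part of $\mathcal P_t$, because $y$ was entered by time $t$.
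3. The vertices $(h,x)$ with $h$ finished by time $t$. They lie in $Z$.
4. The vertices $(h,x)$ with $h$ entered by time $t+1$ but not finished by time $t$. All such nodes $h$ lie on one root-to-leaf path, so there is at most one such vertex by Lemma 10.

Each of these sets lies in one part of $\mathcal P_t$. Hence $\mathrm{mw}_1(G)\le4$. ∎
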